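\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theor]{Remarks}

\newcommand{\RR}{\mathbb R}
\newcommand{\FH}{\mathfrak H}
\newcommand{\FF}{\mathfrak F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ga}{\Gamma}
\newcommand{\by}{\mathbf y}
\newcommand{\st}{\operatorname{st}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Ranexp}{\RR_{\mathrm{an},\exp}}

\begin{document}
\title{Tame topology of period maps with discrete monodromy}
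\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that period maps are topologically tame for every discrete
monodromy group, arithmetic or not. The variation of Hodge structure
may be real or complex, and its local monodromy need not be
quasi-unipotent. It follows that fibre products and images of such
period maps are algebraic. If the local monodromy is quasi-unipotent,
the image is quasi-projective. This extends theorems of Klingler,
Bakker--Klingler--Tsimerman and Bakker--Brunebarbe--Tsimerman, which
require an arithmetic group.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Discrete quotients of Hodge domains}
Let $G$ be the identity component of an adjoint semi-simple real
algebraic group. Let $D$ be the $G$-conjugacy class of a homomorphism
$h:U(1)\to G$ such that conjugation by $h(-1)$ is a Cartan
involution. Each point of $D$ defines a polarized real Hodge structure
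of weight $0$ on the Lie algebra of $G$. The domain $D$ is open in a
flag variety $\check D$, and carries Griffiths' horizontal
distribution. We fix a $G$-invariant Riemannian distance $d$ on
$D$. Mumford--Tate domains, and the period domains of real or complex
Hodge structures, are of this form.

Let $\Ga\subset G$ be a discrete subgroup and
$\pi:D\to\Ga\backslash D$ the projection. The quotient is a complex
analytic space, and a manifold if $\Ga$ is torsion-free. Let $S$ be a
smooth complex quasi-projective variety, not necessarily connected. A
\emph{period map} $\Phi:S\to\Ga\backslash D$ is a map induced, on each
component, by a holomorphic horizontal map from the universal cover to
$D$, equivariant under a homomorphism $\pi_1(S)\to\Ga$. After a finite
\'etale cover, every polarized real or complex variation of Hodge
structure with discrete monodromy gives such a map.

\subsection{Moderate geometry of period maps}
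Throughout, \emph{definable} refers to the o-minimal structure
$\Ranexp$. For arithmetic $\Ga$, the definability of period maps is
the main theorem of Klingler \cite{Kl} and of Bakker, Klingler and
Tsimerman \cite{BKT}. It has since been extended to mixed variations
\cite{BBKT} and refined to a smaller, effective, structure
\cite{Bin}. In all these works the target is an arithmetic quotient,
and the proofs rest on the reduction theory of arithmetic groups.

Our main result is that discreteness is enough.

\begin{theor}\label{main}
Let $\Ga\subset G$ be any torsion-free discrete subgroup and let
$\Phi:S\to\Ga\backslash D$ be a period map. There is a definable open
subset $\FF\subset D$ with the following properties.
\begin{itemize}
\item[(1)] The set $\{\gamma\in\Ga:\gamma\FF\cap\FF\neq\emptyset\}$ is
finite. Hence the open set $U:=\pi(\FF)$ is a definable complex
manifold in such a way that $\pi:\FF\to U$ is definable.
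\item[(2)] The image of $\Phi$ lies in $U$, and $\Phi:S\to U$ is
definable.
\end{itemize}
\end{theor}

\begin{rems}
(1) The group $\Ga$ need not be finitely generated, contained in a
lattice, or defined over a number field. The local monodromies need
not be quasi-unipotent.

(2) One cannot take $U=\Ga\backslash D$ in general, since a definable
manifold has finitely generated fundamental group.

(3) A subset of $\Phi(S)^k$ is definable if and only if its preimage
in $S^k$ is. So the structure induced on $\Phi(S)$ does not depend on
$\FF$, and for arithmetic $\Ga$ it is that of \cite{BKT}. As $S$ may
be disconnected, any finite number of period maps are definable in a
common $U$.
\end{rems}

Theorem \ref{main} comes from a finiteness statement which replaces
the Siegel property of arithmetic groups. Let $\FH$ be the upper
half-plane. A \emph{local period map} is a holomorphic horizontal map
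$\Phi:\FH^n\to D$ such that $\Phi(z+e_i)=T_i\Phi(z)$ for commuting
elements $T_1,\dots,T_n\in\Ga$. We write $z_i=x_i+\sqrt{-1}\,y_i$ and
put
\[
\Sigma=\{z\in\FH^n: |x_i|\le1,\ y_i\ge1\text{ for all }i\},\qquad
\sigma(z)=1+\max_i y_i .
\]

\begin{theor}\label{siegel}
Let $\Ga\subset G$ be any discrete subgroup. Let $\Phi,\Phi'$ be local
period maps with monodromy in $\Ga$, with sectors
$\Sigma,\Sigma'$. There is an integer $K$ such that only finitely many
$\gamma\in\Ga$ satisfy
\[
d\bigl(\Phi(z),\gamma\Phi'(z')\bigr)\le
\min\bigl(\sigma(z),\sigma(z')\bigr)^{-K}
\]
for some $z\in\Sigma$ and $z'\in\Sigma'$.
\end{theor}

The right-hand side cannot be replaced by a positive constant, because
$d(\Phi(z),T_i^k\Phi(z))=O(k/y_i)$.

There are no Siegel sets for a general $\Ga$, so the proof has to be
different from that of \cite{Kl,BKT}. At a point where the two maps
meet, suitable powers of the local monodromies of both are close to
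the identity. By the Zassenhaus lemma they generate a nilpotent
group. Their logarithms are also almost horizontal at that point, and
we show that this confines them to a finite set. We then slide the
point of intersection down both cusps and conclude by induction on the
number of orders of magnitude among the $y_i$ and $y'_j$. This
induction, and the device of moving a point along a relation between
monodromy logarithms, are modelled on the work of Cattani, Deligne and
Kaplan on Hodge classes \cite{CDK}. Only the one-variable
$SL_2$-orbit theorem is used.

\subsection{Algebraicity of period images}
Griffiths conjectured that the image of the period map of an integral
variation is quasi-projective. After work of Griffiths \cite{Gri} and
Sommese \cite{Som}, this was proved by Bakker, Brunebarbe and
Tsimerman \cite{BBT}. Liu and Shen \cite{LS} give another proof, also
for arithmetic quotients. Theorem \ref{main} allows us to drop
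integrality.

\begin{theor}\label{alg}
Let $\Ga\subset G$ be any discrete subgroup, and let
$\Phi:S\to\Ga\backslash D$ and $\Phi':S'\to\Ga\backslash D$ be period
maps.
\begin{itemize}
\item[(1)] The set $\{(s,s'):\Phi(s)=\Phi'(s')\}$ is a closed
algebraic subset of $S\times S'$.
\item[(2)] Suppose $\Ga$ is torsion-free. Then $\Phi$ is the composite
of a dominant algebraic morphism $S\to Z$, with $Z$ a separated
algebraic space of finite type, and a closed analytic embedding
$Z\hookrightarrow\Ga\backslash D$.
\item[(3)] If in addition the local monodromies of $\Phi$ at infinity
are quasi-unipotent, then the Griffiths bundle is ample on $Z$. In
particular $Z$ is quasi-projective.
\end{itemize}
\end{theor}

To my knowledge, the following was known for non-arithmetic $\Ga$. The
case of projective $S$ is classical \cite{Gri}. Lattices in $PU(n,1)$
are covered by the compactification of Mok \cite{Mok}; see \cite{BU}
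for the o-minimal aspects. In general, the Stein factorization of a
proper period map is a Shafarevich morphism, and these are algebraic
\cite{Bru,BBT2}. The Stein factorization does not record how the
branches of the image meet one another. The new content of Theorem
\ref{alg} is that they meet along finitely many algebraic
subvarieties.

I do not prove that $Z$ is quasi-projective when the local monodromy
is not quasi-unipotent. The proof of Theorem \ref{siegel} gives no
effective bound on $K$ or on the number of $\gamma$.

\section{Definability of the period map}

\subsection{Reduction to local period maps}\label{local}
Choose a smooth compactification $\overline S$ of $S$ with simple
normal crossing boundary. Near a point $s\in\overline S$, choose
polydisc coordinates $q_1,\dots,q_n$ such that the boundary is
$q_1\cdots q_k=0$, with $q_i(s)=0$ for $i\le k$ and
$0<|q_i(s)|<e^{-2\pi}$ for $i>k$. Put $q_i=e^{2\pi\sqrt{-1}z_i}$. By
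compactness we obtain finitely many definable maps
$p_\alpha:\Sigma_\alpha\to S$ whose images cover $S$, and local period
maps $\Phi_\alpha$ with $\pi\circ\Phi_\alpha=\Phi\circ p_\alpha$.

Each $\Phi_\alpha$ is definable on $\Sigma_\alpha$. Indeed, by the
nilpotent orbit theorem the Hodge filtration extends to a filtration
of Deligne's extension by subbundles. This is \cite[(4.12)]{Sch} for
quasi-unipotent monodromy, and is proved in \cite{Deng} in general; see
also \cite{SS}. It means that
\[
\Phi_\alpha(z)=\exp\Bigl(\sum z_iL_i\Bigr)\Psi(q),
\]
where $\Psi$ is holomorphic on the full polydisc and the $L_i$ are
commuting logarithms of the $T_i$. The eigenvalues of $T_i$ have
modulus one (Lemma \ref{approx} below). So the entries of
$\exp(z_iL_i)$ are linear combinations of functions
$z_i^ke^{\sqrt{-1}az_i}$ with $a$ real. These are definable when $x_i$
is bounded.

\subsection{Proof of Theorem \ref{main} assuming Theorem \ref{siegel}}
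Choose $K$ so that Theorem \ref{siegel} holds for all pairs
$(\Phi_\alpha,\Phi_\beta)$. For $F\in D$ let $\|\cdot\|_F$ be the Hodge
norm, and let $J_F$ be the real operator acting by $\sqrt{-1}\,p$ on
the Hodge summand of type $(p,-p)$. The function
$\varrho(F,F')=\|J_F-J_{F'}\|_F$ is semi-algebraic and $G$-invariant,
and it is comparable to $d(F,F')$ when either is small. For small
$\varepsilon>0$ put
\[
\FF=\bigl\{F\in D:\ \varrho(\Phi_\alpha(z),F)<\varepsilon\,\sigma(z)^{-K}
\text{ for some }\alpha\text{ and some }z\in\Sigma_\alpha\bigr\}.
\]
This set is open and definable. Each of its points is within distance
$\frac12\sigma(z)^{-K}$ of some $\Phi_\alpha(z)$. By Theorem
\ref{siegel}, only finitely many $\gamma$ satisfy
$\gamma\FF\cap\FF\ne\emptyset$.

Thus $\Ga$ induces on $\FF$ a closed \'etale definable equivalence
relation. The quotient by such a relation exists in the definable
category \cite[\S2]{BBT}, which gives (1). The maps
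$\Phi\circ p_\alpha=\pi\circ\Phi_\alpha$ take values in $U$ and are
definable, which gives (2). \qed

\section{Proof of Theorem \ref{siegel}}

\subsection{Reminders and conventions}
Let $V$ be the Lie algebra of $G$, with its polarization $Q$. Then $G$
is closed in $O(V,Q)$. So we may replace $G$ by the identity component
of $O(V,Q)$, and $D$ by a component of the period domain of $V$.

The letter $E$ denotes a representation obtained from $V$ by tensor
products, duals and exterior powers. Each point of $D$ gives a real
Hodge structure of weight $0$ on $E$. For the point $\Phi(z)$ we write
$F^p_zE$ and $\|\cdot\|_z$ for the Hodge filtration and the Hodge
norm. We fix a base point $o\in D$, with Hodge norm $|\cdot|$. We use
two classical facts.

\smallskip
\noindent\textbf{(S)} Holomorphic horizontal maps $\FH\to D$ are
Lipschitz for the Poincar\'e metric, with a constant depending only on
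$D$ \cite[\S3]{Sch}. Hence $d(o,\Phi(z))=O(\log\sigma(z))$ on
$\Sigma$. So the norms $\|\cdot\|_z$ and $|\cdot|$ agree up to a fixed
power of $\sigma(z)$. Near $\Phi(z)$, the same holds for $d$ and a
fixed Riemannian distance on $\check D$.

\smallskip
\noindent\textbf{(M)} Let $N\in\operatorname{Lie}G$ be nilpotent, with
weight filtration $W=W(N)$. Let $F\in\check D$ satisfy
$NF^p\subset F^{p-1}$ and $e^{\sqrt{-1}tN}F\in D$ for large $t$. Then
$(W,F)$ is a mixed Hodge structure polarized by $N$
\cite[(6.16)]{Sch}, \cite[\S3]{CKS}. There is a unique real operator
$\delta$, with components of types $(a,b)$ where $a,b<0$, such that
$(W,\hat F)$ is split over $\RR$, where $\hat F=e^{-\sqrt{-1}\delta}F$
\cite[(2.20)]{CKS}. It is functorial, depends continuously on $(W,F)$,
and commutes with $N$. Let $Y$ act by $a+b$ on the summand of type
$(a,b)$ of $(W,\hat F)$. Then $Y\in\operatorname{Lie}G$ and
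$[Y,N]=-2N$. The point $e^{\sqrt{-1}N}\hat F$ lies in $D$. For its
Hodge form, $Y$ is self-adjoint and $Y=[N^*,N]$ \cite[(3.12)]{CKS}.

\smallskip
To keep track of orders of magnitude we work in an ultrapower. Its
elements are sequences modulo a fixed non-principal ultrafilter on
$\mathbb N$, and ${}^*X$ is the set of classes of sequences in $X$. An
element is \emph{standard} if it is represented by a constant
sequence. A bounded element $a$ of a finite-dimensional vector space
is infinitesimally close to a unique standard element $\st(a)$. We
write $a\lesssim b$ if $a/b$ is bounded, $a\asymp b$ if
$a\lesssim b\lesssim a$, and $a\ll b$ if $a/b$ is infinitesimal. A
quantity is \emph{$\sigma$-negligible} if it is $\lesssim\sigma^{-K}$
for every standard $K$. For bounded $\sigma\geq1$ this just means that
it is bounded. Discreteness will be used in the following form:
\begin{equation}\label{discrete}
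\text{every bounded element of ${}^*\Ga$ is standard.}
\end{equation}

\subsection{Approximation by nilpotent orbits}
Let $\Phi$ be a local period map. Write the Jordan decomposition of
$T_i$ as $R_ie^{N_i}$, with $R_i$ semi-simple. The following is a weak
form of the nilpotent orbit theorem. We include the proof because we
need it uniformly in the remaining variables.

\begin{lem}\label{approx}
The eigenvalues $\lambda$ of $R_i$ have modulus one. For each $K$
there is $C$ such that, for all $z\in\Sigma$:
\begin{itemize}
\item[(1)] $\|N_i\|_z\le C/y_i$, and
$\|R_i^k-1\|_z\le C\max_\lambda|\lambda^k-1|$ for all integers $k$;
\item[(2)] the tangent vector $\partial\Phi/\partial z_i-N_i\cdot\Phi(z)$
has length at most $Cy_i^{-K}$;
\item[(3)] for the norm $\|\cdot\|_z$, the operator $N_i$ is within
$Cy_i^{-K}$ of $F_z^{-1}\End V$, and $R_i$ is within $Cy_i^{-K}$ of
$F^0_z\End V$.
\end{itemize}
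\end{lem}

\begin{proof}
We freeze the other variables and drop the index $i$. All norms are
taken at $z$. By (S), $\|T^k\|=O(1)$ for $|k|\le y$. As $y$ can be
arbitrarily large, the eigenvalues have modulus one. The spectral
projectors of $T$ are fixed polynomials in $T$, so they have bounded
norm. This gives the estimate for $R^k-1$. It also shows that the
polynomial $k\mapsto e^{kN}$ is bounded at the integers $|k|\le y$,
whence $\|N\|=O(1/y)$.

For (2) and (3) we may assume that $y$ is large. Put $J(z)=J_{\Phi(z)}$.
By (S) and Cauchy's estimates, $\partial_x^kJ=O(y^{-k})$ on a disc
around $z$ of radius proportional to $y$. Let $A=\Ad T$, so that
$J(z+1)=AJ(z)$. Then $(A-1)^KJ$ is a $K$-th finite difference, and is
$O(y^{-K})$. On the generalized eigenspaces of $A$ for eigenvalues
other than $1$, the inverse of $A-1$ is a fixed polynomial in $A$. So
the component of $J$ in these spaces is $O(y^{-K})$. Therefore
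$RJR^{-1}=J+O(y^{-K})$, which gives (3) for $R$.

On the remaining generalized eigenspace we have $\ad N=\log A$. Hence,
for $K$ large,
\[
[N,J]=\sum_{0<k<K}\frac{(-1)^{k+1}}{k}(A-1)^kJ+O(y^{-K})
=\partial_xJ+O(y^{-K}).
\]
The second equality is Newton's finite difference formula for the
derivative, which is exact on polynomials of degree less than
$K$. Since $F\mapsto J_F$ is an equivariant immersion, this proves
(2). As $\Phi$ is horizontal, (3) for $N$ follows.
\end{proof}

Now let $z\in{}^*\Sigma$. Its \emph{scale} is any number $\sigma\ge1$
with $\sigma\asymp\sigma(z)$. Its \emph{depth} is the number of
$\asymp$-classes among those $y_i$ which are infinite. When $\sigma$
is infinite we put
\[
I=\{i:y_i\asymp\sigma\},\qquad \xi_i=\st(y_i/\sigma),\qquad
N=\sum_{i\in I}\xi_iN_i,\qquad
\tau=\max\bigl(1,\ \max_{i\notin I}y_i\bigr).
\]
Thus $\xi_i>0$ exactly for $i\in I$, the operator $N$ is standard, and
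$\tau\ll\sigma$.

Consider the points $w\in{}^*\Sigma$ which differ from $z$ only in the
imaginary parts of the coordinates in $I$. For such a point let $s$ be
the least of these imaginary parts. Call $w$ \emph{$B$-balanced} if
they are all at most $Bs$, and $\tau\le Bs$.

\begin{lem}\label{orbit}
There is $\tilde F\in{}^*\check D$ with $N_i\tilde F^p\subset\tilde F^{p-1}$
for $i\in I$, such that
\[
\theta(w):=\exp\Bigl(\sum_{i\in I}w_iN_i\Bigr)\tilde F
\]
has the following property. For all standard $B$ and $K$ there is a
standard $C$ such that $\theta(w)\in{}^*D$ and
$d(\theta(w),\Phi(w))\le Cs^{-K}$ whenever $w$ is $B$-balanced and
$s\ge C$.
\end{lem}

\begin{proof}
Put $\Psi(w)=\exp(-\sum_{i\in I}w_iN_i)\Phi(w)$, and use the fixed
distance on $\check D$. At $B$-balanced points the exponential factor
and its inverse have Lipschitz constants polynomial in $s$. By (S) and
Lemma \ref{approx}(2), the derivatives of $\Psi$ in the variables of
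$I$ are therefore $O(s^{-K})$ for every $K$. Join $w$ to the diagonal,
where all these imaginary parts equal $s$, and then let
$s\to\infty$. We find that $\Psi$ has a limit $\tilde F$, and that
$\Psi(w)$ is within $O(s^{-K})$ of it. The estimate follows from (S),
and the horizontality from Lemma \ref{approx}(3).
\end{proof}

\begin{defi}
A \emph{lowering} of $z$ is a point $z^*$ as above, of scale
$\sigma^*\ll\sigma$, such that $y_i^*\asymp\sigma^*$ for $i\in I$, and
such that $d(\theta(w),\Phi(w))\le1$ on the ray
$w=z^*+\sqrt{-1}\,t\xi$, $t\ge0$.
\end{defi}

By Lemma \ref{orbit} the last condition is automatic when $\sigma^*$
is infinite. A lowering of scale $\sigma^*\asymp\tau$ has smaller
depth than $z$. We write $\by=(y_i)_{i\in I}$ and
$\by^*=(y^*_i)_{i\in I}$.

\begin{lem}\label{lower}
Let $\phi$ be a standard linear map on $\RR^I$ with $\phi(\xi)=0$.
There is a lowering $z^*$, of scale $\sigma^*=\max(\tau,|\phi(\by)|)$,
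such that $\phi(\by^*)=\phi(\by)$. If $\sigma^*\gg\tau$, then the
vector $\xi^*=\st(\by^*/\sigma^*)$ satisfies $\phi(\xi^*)\neq0$.
\end{lem}

\begin{proof}
Since $\phi(\xi)=0$ we have $\sigma^*\ll\sigma$. Choose $\beta$ with
$\phi(\beta)=\phi(\by)$ and $|\beta|\lesssim\sigma^*$. Take
$\by^*=\beta+C\sigma^*\xi$ with $C$ standard and large. If
$\sigma^*\gg\tau$, then $\phi(\xi^*)=\st(\phi(\by)/\sigma^*)$ has norm
one.
\end{proof}

\subsection{Almost horizontal vectors}

\begin{defi}
Let $z\in{}^*\Sigma$ have scale $\sigma$, and let $p\ge0$ be an
integer. We denote by $\cH_z(p)$ the set of real vectors $v\in{}^*E$
such that $\|v\|_z\lesssim\sigma^{-p}$ and the distance from $v$ to
$F_z^{-p}E$ is $\sigma$-negligible. We say that $v$ is \emph{small} if
$\|v\|_z\ll\sigma^{-p}$.
\end{defi}

By (S) it does not matter whether the distance is measured with
$\|\cdot\|_z$ or with $|\cdot|$. If $z$ has depth $0$, then $\cH_z(p)$
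consists of the bounded real vectors, and the small ones are the
infinitesimal ones. The index $p$ is additive under tensor
products. By Lemma \ref{approx}, $N_i\in\cH_z(1)$ for $i\in I$.

Suppose that $\sigma$ is infinite, and choose $g\in{}^*G$ with
$g\Phi(z)=o$. For $v\in\cH_z(p)$ we put
\[
\bar v=\st(\sigma^p g v)\in F_o^{-p}E .
\]
Thus $v$ is small if and only if $\bar v=0$. In particular we have the
standard operator $\bar N=\st(\sigma gNg^{-1})$.

\begin{prop}\label{descent}
Let $z\in{}^*\Sigma$. In \textup{(1)} and \textup{(2)} assume that its
scale is infinite.
\begin{itemize}
\item[(1)] The pair $(W(\bar N),e^{-\sqrt{-1}\bar N}o)$ is a mixed
Hodge structure, split over $\RR$ and polarized by $\bar N$. Let $Y$
be its grading, as in \textup{(M)}.
\item[(2)] Let $z^*$ be a lowering of $z$, and let $v\in\cH_z(p)$ be
killed by $\sum_{i\in I}(y_i-y_i^*)N_i$. Then $v\in\cH_{z^*}(p)$. If
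the component of $\bar v$ of $Y$-weight $-2p$ vanishes, then $v$ is
small at $z^*$.
\item[(3)] A non-zero standard vector in $\cH_z(p)$ is not small.
\end{itemize}
\end{prop}

\begin{proof}
We first show that if (3) holds at a lowering $z^*$, then (1) holds,
and (2) holds for this lowering.

Choose $g^*\in{}^*G$ with $g^*\theta(z^*)=o$, and put
$n=\sigma^*g^*N(g^*)^{-1}$. This operator is bounded and horizontal at
$o$. For $t\ge0$ we have
\[
e^{\sqrt{-1}tn}o=g^*\theta(z^*+\sqrt{-1}\,t\sigma^*\xi)\in{}^*D,
\]
and this point is at bounded distance from $o$ when $t$ is bounded. So
(M) applies both to $(n,o)$ and to $(\st(n),o)$.

The standard operator $\wedge^jN^k$ on $\wedge^jV$ lies in
$\cH_{z^*}(jk)$. By (3) at $z^*$, it is either zero or not small. Hence
$n^k$ and $\st(n)^k$ have the same rank for all $k$, and $W(n)$ is
infinitesimally close to $W(\st(n))$. Let $\delta$, $\hat F$ and $Y_1$
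be attached by (M) to $(n,o)$. By continuity, $\delta$ and the
projectors of the bigrading of $(W(n),\hat F)$ are bounded, and
$e^{\sqrt{-1}n}\hat F$ is infinitesimally close to a standard point of
$D$.

Take $t=\sigma/\sigma^*$, which is infinite. Then
\[
t^{Y_1/2}e^{\sqrt{-1}tn}o
=e^{\sqrt{-1}n}\exp\bigl(\sqrt{-1}\Ad(t^{Y_1/2})\delta\bigr)\hat F
\]
is infinitesimally close to $e^{\sqrt{-1}n}\hat F$. Also,
$z^*+\sqrt{-1}\,\sigma\xi$ is infinitesimally close to $z$ in the
Poincar\'e metric. So $e^{\sqrt{-1}tn}o$ is at infinitesimal distance
from $g^*\Phi(z)$. It follows that
\[
g=b\,t^{Y_1/2}g^*\qquad\text{with $b\in{}^*G$ bounded}.
\]
Consequently $\bar N=\st(bnb^{-1})$ and
$o=\st(b\,e^{\sqrt{-1}n}\hat F)$. This proves (1), with
$Y=\st(bY_1b^{-1})$.

For (2), put $u=(\sigma^*)^pg^*v$, and let $u_l$ be its component of
$Y_1$-weight $l$. Since $\sigma^pgv=b\,t^pt^{Y_1/2}u$, each
$t^{p+l/2}u_l$ is bounded. So $u_l$ is infinitesimal for $l>-2p$ and
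bounded for $l=-2p$. Moreover $u_{-2p}$ is infinitesimal if the
corresponding component of $\bar v$ vanishes.

The operator $\exp(\sqrt{-1}\sum(y_i-y_i^*)N_i)$ fixes $v$ and carries
$\theta(z^*)$ to $\theta(z)$. So $v$ lies in the step $F^{-p}$ of
$\theta(z^*)$, up to a $\sigma$-negligible error. With the same
accuracy, $e^{-\sqrt{-1}\delta}u$ has no component of type $(a,a')$
with $a<-p$. As $u$ is real, $e^{\sqrt{-1}\delta}u$ has no component
with $a'<-p$. If $a+a'<-2p$, one of these two inequalities holds. So,
up to a $\sigma$-negligible error, the component of $u$ of type
$(a,a')$ is a bounded linear function of the components of higher
weight. By descending induction on the weight, $u$ is bounded, and it
is infinitesimal if $u_{-2p}$ is. Since $d(\theta(z^*),\Phi(z^*))$ is
$\sigma^*$-negligible, (2) follows.

We now prove (3) by induction on the depth, which completes the
proof. Depth $0$ is trivial. Let $v\ne0$ be standard and small at
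$z$. Applying a suitable monomial in the $N_i$, $i\in I$, and
increasing $p$, we may assume that all these $N_i$ kill $v$. Take a
lowering $z^*$ of scale $\tau$ (Lemma \ref{lower} with $\phi=0$). It
has smaller depth, so (3) holds at $z^*$, and (2) applies. Then $v$ is
small at $z^*$, a contradiction.
\end{proof}

By (1), the operator $\delta$ of the mixed Hodge structure
$(W(\bar N),o)$ is $\bar N$. A real vector in
$F_o^{-p}\cap W(\bar N)_{-2p}$ defines a morphism from $\RR(p)$ to this
mixed Hodge structure. By functoriality of $\delta$ we obtain:
\begin{equation}\label{hodgeclass}
\text{a real vector in $F_o^{-p}\cap W(\bar N)_{-2p}$ is killed by
$\bar N$ and has $Y$-weight $-2p$.}
\end{equation}

\begin{lem}\label{pure}
Let $z$ have infinite scale and let $v\in\cH_z(p)$.
\begin{itemize}
\item[(1)] If $Nv$ is standard, then $Nv=0$.
\item[(2)] If $v$ is standard, then $\bar v$ has $Y$-weight $-2p$.
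\end{itemize}
\end{lem}

\begin{proof}
We prove both statements by induction on the least $k$ with $N^kv=0$.

(1) Apply (2) to $Nv\in\cH_z(p+1)$. We find that $\bar N\bar v$ has
weight $-2p-2$. By \eqref{hodgeclass} it is killed by $\bar N$. So it
lies in the isotypic component of highest weight $2p+2$, for the
$\mathfrak{sl}_2$-triple containing $\bar N$ and $Y$. Let $v'$ be the
projection of $\bar v$ to this component. The Casimir operator is a
morphism of mixed Hodge structures, so $v'$ is real and lies in
$F_o^{-p}$. Since $\bar Nv'=\bar N\bar v$, we have
$v'\in W(\bar N)_{-2p}$. By \eqref{hodgeclass}, $\bar Nv'=0$. Hence
the standard vector $Nv$ is small. It vanishes by Proposition
\ref{descent}(3).

(2) By (1), $Nv=0$. Let $j$ be the rank of $\bar N^{2p}$ on $E$, and
consider
\[
u=v\wedge(\wedge^jN^{2p})\in\operatorname{Hom}(\wedge^jE,\wedge^{j+1}E).
\]
This vector is standard, is killed by $N$, and lies in $\cH_z(p')$
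with $p'=p+2pj$. The component of $\bar u$ of weight $-2p'$ is
$\bar v_{-2p}\wedge(\wedge^j\bar N^{2p})$. It vanishes, because a
vector of weight $-2p$ in $\ker\bar N$ lies in $\im\bar N^{2p}$.

Apply Lemma \ref{lower} to a map $\phi$ with kernel $\RR\xi$. We get a
lowering with $\by-\by^*$ proportional to $\xi$. By Proposition
\ref{descent}(2), $u$ is small at this lowering. So $u=0$ by
Proposition \ref{descent}(3). Hence $\bar u=0$, which means that
$\bar v\in\im\bar N^{2p}$. Since
$\ker\bar N\cap\im\bar N^{2p}\subset W(\bar N)_{-2p}$, we conclude by
\eqref{hodgeclass}.
\end{proof}

The next statement plays the role of the finiteness theorem for Hodge
classes in \cite{CDK}. It requires no ambient lattice.

\begin{prop}\label{key}
Let $z\in{}^*\Sigma$. Let $\cL\subset{}^*E$ be a set which is stable
under $N_i$ whenever $y_i$ is infinite, and whose bounded elements are
standard. Then every $v\in\cL\cap\cH_z(p)$ is standard.
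\end{prop}

\begin{proof}
We argue by induction on the depth of $z$. Depth $0$ is the
hypothesis. For fixed $z$ we argue by induction on the largest degree
of a monomial in the $N_i$, $i\in I$, which does not kill $v$.

The vectors $N_iv\in\cL\cap\cH_z(p+1)$, $i\in I$, are standard by the
second induction. So $\phi(a)=\sum_{i\in I}a_iN_iv$ is a standard
linear map, and $\phi(\xi)=0$ by Lemma \ref{pure}(1). Let $z^*$ be the
lowering given by Lemma \ref{lower}. Then $v\in\cH_{z^*}(p)$ by
Proposition \ref{descent}(2).

If $\sigma^*\gg\tau$, then Lemma \ref{pure}(1) at $z^*$ gives
$\phi(\xi^*)=0$, contradicting Lemma \ref{lower}. So
$\sigma^*\asymp\tau$, and $z^*$ has smaller depth. The first induction
shows that $v$ is standard.
\end{proof}

\subsection{The role of discreteness}
We return to the two maps $\Phi,\Phi'$, and mark with a prime the
objects attached to $\Phi'$. Let $z\in{}^*\Sigma$ and
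$z'\in{}^*\Sigma'$ have scales $\sigma$ and $\sigma'$, and let
$\gamma\in{}^*\Ga$. We call $(z,z',\gamma)$ a \emph{coincidence} if
$d(\Phi(z),\gamma\Phi'(z'))$ is $\min(\sigma,\sigma')$-negligible. Put
$M_j=\gamma N'_j\gamma^{-1}$.

\begin{lem}\label{standard}
Let $(z,z',\gamma)$ be a coincidence with $\sigma\lesssim\sigma'$.
Suppose that $y'_j$ is infinite and $y'_j\gtrsim\sigma$. Then $M_j$ is
standard and lies in $\cH_z(1)$. If $y'_j\gg\sigma$, then $M_j=0$.
\end{lem}

\begin{proof}
By Lemma \ref{approx}, $M_j\in\cH_z(1)$, and $M_j$ is small if
$y'_j\gg\sigma$. So the last assertion will follow from the first and
Proposition \ref{descent}(3).

The Zassenhaus lemma \cite[Theorem 8.16]{Rag} provides a neighbourhood
$\Omega$ of $1$ in $G$ with the following property: the elements of a
discrete subgroup which lie in $\Omega$ are contained in a connected
nilpotent Lie subgroup. Choose a standard $k>0$ such that the $k$-th
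powers of all eigenvalues of the $R_i$ and of $R'_j$ are close to $1$.
Consider the elements
\[
T_i^k\quad(y_i\text{ infinite}),\qquad
\gamma(T'_j)^k\gamma^{-1}=R\,e^{kM_j},\quad\text{where }
R=\gamma(R'_j)^k\gamma^{-1}.
\]
By Lemma \ref{approx}(1) they are close to $1$ for the norm
$\|\cdot\|_z$. So their conjugates by an element carrying $\Phi(z)$ to
$o$ lie in ${}^*\Omega$. Taking Zariski closures, we see that they lie
in a connected nilpotent algebraic group. In such a group the
semi-simple elements are central and the unipotent elements form a
subgroup.

In particular $R$ commutes with $N_i$ whenever $y_i$ is infinite. By
Lemma \ref{approx}, $R\in\cH_z(0)$. Apply Proposition \ref{descent}(2)
repeatedly, with lowerings of scale $\tau$, until the depth is $0$.
This shows that $R$ is bounded.

Let $\cL$ consist of the brackets
$\ad N_{i_1}\cdots\ad N_{i_l}(M_j)$, where $l\ge0$ and the $y_{i_m}$
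are infinite. We check that its bounded elements are standard. If
$M_j$ is bounded, then so is $Re^{kM_j}\in{}^*\Ga$. This element is
standard by \eqref{discrete}, and hence so is $M_j$.

Now let $l\ge1$. The commutator subgroup of a free nilpotent group is a
lattice in the derived group of its Malcev completion. So a standard
positive multiple of the bracket is the logarithm of a product of
commutators of the $e^{kN_i}$ and $e^{kM_j}$. As the semi-simple parts
are central, this product lies in ${}^*\Ga$. If the bracket is
bounded, it is therefore standard by \eqref{discrete}.

Proposition \ref{key} now shows that $M_j$ is standard.
\end{proof}

\subsection{End of the proof}
Suppose that Theorem \ref{siegel} fails. Then for each $K$ we can
choose $z_K,z'_K,\gamma_K$ satisfying its inequality, with the
$\gamma_K$ pairwise distinct. These sequences define a coincidence in
which $\gamma$ is not standard. So it is enough to prove the
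following.

\begin{prop}
In every coincidence $(z,z',\gamma)$, the element $\gamma$ is standard.
\end{prop}

\begin{proof}
Regard $(z,z')$ as a point for the product of the two local period
maps. We argue by induction on its depth.

\smallskip
\emph{Step 1: we may assume that $\sigma\asymp\sigma'$.}
By symmetry suppose that $\sigma\ll\sigma'$. By Lemma \ref{standard},
$N'_j=0$ whenever $y'_j\gg\sigma$. Decrease each of these $y'_j$ to
$\sigma$. By Lemma \ref{approx}(2) this moves $\Phi'(z')$ by a
$\sigma$-negligible distance. We obtain a coincidence with
$\sigma\asymp\sigma'$, and the depth has not increased.

So take $\sigma'=\sigma$. If $\sigma$ is bounded, then $\gamma o$ is at
bounded distance from $o$. Hence $\gamma$ is bounded, and it is
standard by \eqref{discrete}. From now on $\sigma$ is infinite.

\smallskip
\emph{Step 2: a relation between the logarithms.}
By Lemma \ref{standard}, the $M_j$ with $j\in I'$ are standard and lie
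in $\cH_z(1)$. So
\[
\phi(a,a')=\sum_{i\in I}a_iN_i-\sum_{j\in I'}a'_jM_j
\]
is a standard linear map. We claim that $\phi(\xi,\xi')=0$.

Choose $g$ with $g\Phi(z)=o$. We can choose $g'$ with $g'\Phi'(z')=o$
and $g\gamma (g')^{-1}$ infinitesimally close to $1$. Then
$\bar N'=\sum\xi'_j\bar M_j$. By Lemma \ref{pure}(2),
$[Y,\bar N']=-2\bar N'$. Exchanging the roles of the two maps gives
$[Y',\bar N]=-2\bar N$.

By Proposition \ref{descent}(1) and (M), the operators $Y$ and $Y'$
are self-adjoint at $o$, with $Y=[\bar N^*,\bar N]$ and
$Y'=[\bar N'^*,\bar N']$. Hence
\[
\tr(YY')=\tr\bigl([\bar N',Y]\,\bar N'^*\bigr)
=2\tr(\bar N'\bar N'^*)=\tr(Y'^2).
\]
Symmetrically $\tr(YY')=\tr(Y^2)$. So $\tr((Y-Y')^2)=0$, that is
$Y=Y'$. Thus $W(\bar N)=W(\bar N')$. Both $\bar N$ and $\bar N'$ are
the operator $\delta$ of the mixed Hodge structure $(W(\bar N),o)$, so
they are equal. This says that the standard vector
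$\phi(\xi,\xi')\in\cH_z(1)$ is small. It vanishes by Proposition
\ref{descent}(3).

\smallskip
\emph{Step 3: lowering the coincidence.}
Apply Lemma \ref{lower} to $\phi$ and the point $(z,z')$. We get
lowerings $z^*$ and $z'^*$, of a common scale
$\sigma^*\gtrsim\max(\tau,\tau')$, such that
\[
\eta:=\sum_{i\in I}(y_i-y_i^*)N_i=\sum_{j\in I'}(y'_j-y'^*_j)M_j .
\]
Therefore
\[
e^{-\sqrt{-1}\eta}\,\theta(z)=\theta(z^*),\qquad
e^{-\sqrt{-1}\eta}\,\gamma\theta'(z')=\gamma\theta'(z'^*).
\]
By Lemma \ref{orbit}, the distance from $\theta(z)$ to
$\gamma\theta'(z')$ is $\sigma$-negligible. The operator
$e^{-\sqrt{-1}\eta}$ acts on $\check D$ with Lipschitz constant
polynomial in $\sigma$. So by (S) the distance from $\theta(z^*)$ to
$\gamma\theta'(z'^*)$ is $\sigma$-negligible too. Using Lemma
\ref{orbit} again, we see that $(z^*,z'^*,\gamma)$ is a coincidence.

If $\sigma^*\gg\max(\tau,\tau')$, then Step 2 applied to this new
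coincidence gives $\phi(\xi^*,\xi'^*)=0$. This contradicts Lemma
\ref{lower}. Hence $\sigma^*\asymp\max(\tau,\tau')$, and $(z^*,z'^*)$
has smaller depth. By induction $\gamma$ is standard.
\end{proof}

This proves Theorem \ref{siegel}, and with it Theorem \ref{main}.

\section{Algebraicity of period images: proof of Theorem \ref{alg}}

We use the following published results.
\begin{itemize}
\item[(a)] A closed complex analytic subset of an algebraic variety
which is definable is algebraic \cite{PS}.
\item[(b)] Let $\varphi$ be a proper definable holomorphic map from a
separated algebraic space $X$ of finite type to a definable complex
analytic space. Then $X\to\varphi(X)$ is a morphism of algebraic
spaces \cite[Theorem 1.3]{BBT}.
\item[(c)] On such a space $X$, definable morphisms between algebraic
coherent sheaves are algebraic, and so are definable coherent
subsheaves of algebraic coherent sheaves \cite[Theorem 1.4]{BBT}.
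\item[(d)] Let $L$ be a line bundle on such a space $Z$. Suppose that,
for every resolution $X$ of a reduced closed subspace of $Z$, the
pull-back of $L$ extends to a nef and big line bundle on any normal
crossing compactification of $X$, functorially in the
compactification. Then $L$ is ample \cite[Theorem 5.4]{BBT}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{alg}]
(1) The set is closed and analytic, since $\Ga\backslash D$ is a
Hausdorff analytic space. In the notation of \S\ref{local}, its
preimage in $\Sigma_\alpha\times\Sigma'_\beta$ is the union, over
$\gamma\in\Ga$, of the definable sets
$\{\Phi_\alpha(z)=\gamma\Phi'_\beta(z')\}$. By Theorem \ref{siegel}
only finitely many of them are non-empty. So the set is definable, and
it is algebraic by (a).

(2) Let $S^+$ be the complement in $\overline S$ of the boundary
components with non-trivial local monodromy. By Griffiths' removable
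singularity theorem \cite[\S9]{Gri}, $\Phi$ extends to a period map on
$S^+$.

This extension is proper. Indeed, suppose that a sequence in $S^+$
approaches a boundary component with monodromy $T$, and that its image
converges in $\Ga\backslash D$. By (S), conjugates of $T$ in $\Ga$ move
a convergent sequence of points of $D$ by distances tending to zero.
Since $\Ga$ acts freely and properly, $T=1$, a contradiction.

By Theorem \ref{main}, $S^+\to U$ is a proper definable holomorphic
map. Its image $Z$ is closed in $\Ga\backslash D$, and is algebraic by
(b).

(3) The argument is that of \cite[\S6]{BBT}; we check its inputs. Let
$L=\bigotimes_{p>0}\det F^pV$ be the Griffiths bundle. It is a definable
line bundle on $U$. Let $f:S^+\to Z$ be the morphism of (2). The bundle
$f^*L$ is algebraic by Deligne's extension. This algebraic structure
induces the definable structure coming from $U$, by the formula for
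$\Phi_\alpha$ in \S\ref{local}. So $L|_Z$ is a definable coherent
subsheaf of the algebraic sheaf $f_*f^*L$. It is algebraic by (c).

Let $X$ be a resolution of a reduced closed subspace of $Z$. Every
component of $X$ is dominated by a variety mapping to $S^+$. Hence
$X\to\Ga\backslash D$ is a generically immersive period map with
quasi-unipotent local monodromy. As on $S^+$, and by (c), the
pull-back of $L|_Z$ has the algebraic structure given by Deligne's
extension.

All these local monodromies come from the finitely many, finitely
generated, fundamental groups of the components of $Z$. So the orders
of their eigenvalues divide a fixed integer $m$. The canonical
extension of $L^m$ is then a line bundle on every normal crossing
compactification of $X$, and is functorial. It is nef and big, by the
positivity of the Griffiths bundle on horizontal directions
\cite{Gri}, \cite[\S6]{BBT}. By (d), $L|_Z$ is ample.
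\end{proof}

\begin{thebibliography}{BBKT}

\bibitem[BBKT]{BBKT} B. Bakker, Y. Brunebarbe, B. Klingler,
J. Tsimerman, \emph{Definability of mixed period maps},
J. Eur. Math. Soc. 26 (2024), 2191--2209.

\bibitem[BBT]{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman,
\emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232
(2023), 163--228.

\bibitem[BBT2]{BBT2} B. Bakker, Y. Brunebarbe, J. Tsimerman, \emph{The
linear Shafarevich conjecture for quasiprojective varieties and
algebraicity of Shafarevich morphisms}, arXiv:2408.16441.

\bibitem[BKT]{BKT} B. Bakker, B. Klingler, J. Tsimerman, \emph{Tame
topology of arithmetic quotients and algebraicity of Hodge loci},
J. Amer. Math. Soc. 33 (2020), 917--939; erratum, ibid. 36 (2023).

\bibitem[BU]{BU} G. Baldi, E. Ullmo, \emph{Special subvarieties of
non-arithmetic ball quotients and Hodge theory}, Ann. of Math. 197
(2023).

\bibitem[Bin]{Bin} G. Binyamini, \emph{Log-Noetherian functions},
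arXiv:2405.16963.

\bibitem[Bru]{Bru} Y. Brunebarbe, \emph{Existence of the Shafarevich
morphism for semisimple local systems on quasi-projective varieties},
preprint, 2023.

\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, \emph{On the
locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995), 483--506.

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid,
\emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986),
457--535.

\bibitem[Deng]{Deng} Y. Deng, \emph{On the nilpotent orbit theorem of
complex variations of Hodge structure}, Forum Math. Sigma 11 (2023).

\bibitem[Gri]{Gri} P. Griffiths, \emph{Periods of integrals on
algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970), 125--180.

\bibitem[Kl]{Kl} B. Klingler, \emph{Tame topology of arithmetic
quotients and algebraicity of Hodge loci}, arXiv preprint, March 2018.

\bibitem[LS]{LS} K. Liu, Y. Shen, \emph{Algebraicity, Hodge gradings,
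and the geometry of period images}, arXiv:2611.04471.

\bibitem[Mok]{Mok} N. Mok, \emph{Projective algebraicity of minimal
compactifications of complex-hyperbolic space forms of finite volume},
in Perspectives in analysis, geometry, and topology, Progr. Math. 296,
Birkh\"auser, 2012.

\bibitem[PS]{PS} Y. Peterzil, S. Starchenko, \emph{Complex analytic
geometry and analytic-geometric categories}, J. Reine Angew. Math. 626
(2009), 39--74.

\bibitem[Rag]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie
groups}, Springer, 1972.

\bibitem[SS]{SS} C. Sabbah, C. Schnell, \emph{Degenerating complex
variations of Hodge structure in dimension one}, arXiv:2206.08166.

\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. 22 (1973),
211--319.

\bibitem[Som]{Som} A. Sommese, \emph{On the rationality of the period
mapping}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 5 (1978), 683--717.

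\end{thebibliography}

\end{document}
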